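\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ocM}{\overline{\mathcal{M}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\genus}{\operatorname{genus}}
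\newcommand{\hyp}{\mathrm{hyp}}

\begin{document}

\title[The tropicalization of effective divisors]{The tropicalization of effective divisors on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the tropicalization of an effective divisor on $\ocM_g$ can be at any tropical curve, up to a factor depending only on the number of edges. The answer is the minimum of a quadratic form subject to isoperimetric inequalities on the graph, and one divisor achieves it at all tropical curves at once. In particular, we determine the effective cone of $\ocM_g$, in all of its coordinates, up to an absolute constant. The proof rests on an inequality, valid in every genus, that bounds the tropicalization of a divisor by squared geodesic lengths on a single hyperbolic surface.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

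\section{Introduction}

Much of what is known about the birational geometry of $\ocM_g$ comes from constructing effective divisors and computing their classes $a\lambda-\sum b_i\delta_i$ \cite{HMu,EH,HMo,FP}. If the divisor has no boundary components, then $b_i$ is the order of vanishing of a section of $a\lambda$ along the boundary divisor $\Delta_i$. To describe the effective cone is to say how large these orders can be. The survey \cite{CFM} gives an account of this problem.

The boundary divisors are the rays in a much larger space of valuations. Abramovich, Caporaso and Payne \cite{ACP}, building on work of Thuillier \cite{Thuillier}, identify the skeleton of $\ocM_g$ with the moduli space $M_g^{\trop}$ of tropical curves. Every tropical curve therefore measures an order of vanishing, and a divisor gives a piecewise linear function on $M_g^{\trop}$. The class of the divisor records only the values of this function on the rays.

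Our goal is to find the maximal size of this function. We show that it is governed by hyperbolic geometry. The edges of a tropical curve correspond to disjoint closed geodesics, and orders of vanishing correspond to squares of their lengths.

\subsection{The tropicalization of a section}

We work over the complex numbers, and use the ample line bundle $\kappa=12\lambda-\delta$, written additively. By a \emph{section of weight $m$} we mean a nonzero element $s\in H^0(\ocM_g,m\kappa)$, with $m\geq 1$. We write a tropical curve as $\Gamma=(G,w)$, where $G$ is a stable weighted graph of genus $g$ and $w_e>0$ is the length of the edge $e$. The letter $\ell$ is reserved for hyperbolic lengths.

\begin{definition}
The \emph{tropicalization} of a section $s$ of weight $m$ is the function on $M_g^{\trop}$ given by
\[
\trop(s)(\Gamma)=\frac1m\val_\Gamma(s),
\]
where $\val_\Gamma$ is the monomial valuation corresponding to $\Gamma$ under \cite[Theorem~1.2.1]{ACP}.
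\end{definition}

\noindent An explicit formula is recalled in Section~\ref{Sec:exponents}.

Let $h(v)$ and $n_v$ be the weight and the valence of a vertex $v$. For a set of vertices $S$, let $\partial S$ be the set of edges joining $S$ to its complement, and put
\[
\chi(S)=\sum_{v\in S}\bigl(2h(v)-2+n_v\bigr),\qquad
\phi(S)=\log\binom{2g-2}{\chi(S)}.
\]

\begin{definition}\label{Def:energy}
A vector $x\in\RR^{E(G)}$ is \emph{admissible} if
\[
x_e\geq\log g\ \text{ for all } e\in E(G),\qquad
\sum_{e\in\partial S}x_e\geq\phi(S)\ \text{ for all } S\subset V(G).
\]
The \emph{isoperimetric energy} of $\Gamma=(G,w)$ is
\[
\cE(\Gamma)=\min\Bigl\{\sum_e w_ex_e^2\ :\ x \text{ admissible}\Bigr\}.
\]
\end{definition}

For instance, suppose $G$ has two vertices and no loops. Let $S$ consist of one vertex, and let $R=(\sum w_e^{-1})^{-1}$ be the effective resistance between the two. Then $\cE(\Gamma)$ is within a factor of $2$ of $(\log g)^2\sum w_e+\phi(S)^2R$.

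\subsection{Main results}

The first result says that $\cE$ is the largest possible tropicalization, up to constants.

\begin{theorem}\label{Th:main}
There is an integer $g_0$ such that the following hold for all $g\geq g_0$.
\begin{enumerate}
\item There is a section $s_0$ such that, for every tropical curve $\Gamma$ of genus $g$,
\[
\trop(s_0)(\Gamma)\geq\frac{\cE(\Gamma)}{200\pi^2}.
\]
\item For every section $s$ and every tropical curve $\Gamma$ of genus $g$ with $k$ edges,
\[
\trop(s)(\Gamma)\leq C_k\,\cE(\Gamma),
\]
where $C_k$ depends only on $k$.
\end{enumerate}
\end{theorem}

On the tropical curves with one edge, of length one, $\cE$ takes the values
\[
\beta_0=(\log g)^2,\qquad
\beta_i=\Bigl(\log\binom{2g-2}{2i-1}\Bigr)^2\quad(1\leq i\leq g/2).
\]
For $i\geq1$, the number $\beta_i$ is comparable to $\bigl(i\log(g/i)\bigr)^2$. Restricting the theorem to these curves describes the effective cone.

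\begin{theorem}\label{Th:cone}
There are absolute constants $c,C>0$ with the following property. Let $g$ be sufficiently large, and let $D=a\lambda-\sum b_i\delta_i$ be a divisor class on $\ocM_g$ with $a>0$.
\begin{enumerate}
\item If $b_i\leq c\,a\beta_i$ for all $i$, then $D$ is big.
\item If $D$ is pseudoeffective, then $b_i\leq C\,a\beta_i$ for all $i$.
\end{enumerate}
\end{theorem}

Thus the slice $a=1$, $b_i\geq0$ of the effective cone lies between two homothetic boxes, whose ratio stays bounded although the dimension grows with $g$. We also obtain an inequality for fibered surfaces.

\begin{corollary}\label{Cor:height}
For $g\geq g_0$ there is a dense open subset $U\subset\cM_g$ with the following property. If $\mathcal C\to B$ is a family of stable curves over a smooth projective curve and some fiber lies in $U$, then
\[
\omega_{\mathcal C/B}^2\ \geq\ \frac1{200\pi^2}\sum_{b\in B}\cE(\Gamma_b),
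\]
where $\Gamma_b$ is the tropicalization of the family at $b$.
\end{corollary}

The upper bounds come from the next result, which has no unspecified constants. A \emph{multicurve} on a closed hyperbolic surface is a union of disjoint simple closed geodesics. Its \emph{dual graph} is the dual graph of the stable curve obtained by pinching these geodesics.

\begin{theorem}\label{Th:lengths}
Let $g\geq2$, and let $s$ be a section that vanishes on the boundary of $\ocM_g$. Then there is a closed hyperbolic surface $X$ of genus $g$ such that
\[
\trop(s)(G,w)\ \leq\ \frac1{4\pi^2}\sum_{e}w_e\,\ell_X(\gamma_e)^2
\]
for every multicurve $\bigcup\gamma_e$ on $X$, with dual graph $G$, and every choice of $w$.
\end{theorem}

Theorem~\ref{Th:lengths} is proved in Section~\ref{Sec:grafting}, and the first part of Theorem~\ref{Th:main} in Section~\ref{Sec:sections}. The remaining statements are deduced in Section~\ref{Sec:proofs}, using the multicurves constructed in Section~\ref{Sec:multicurves}.

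Two things are left open. We do not find the optimal constants. We also do not find the maximal order of growth on cones whose dimension grows with $g$; Remark~\ref{Rem:maximal} shows that it is not always given by $\cE$.

\subsection{Divisors, volumes and lengths}

We briefly describe the closest earlier work and the sources of the ideas used below.

\subsubsection{Effective divisors}
The Brill--Noether divisors of \cite{HMu,EH} have $b_i/a=i(g-i)/(g+3)$ for $i\geq1$, which is linear in $i$. By Theorem~\ref{Th:cone}, the extremal growth is at least quadratic. In the opposite direction, the moving curves of \cite{HMo,Pandharipande} give bounds of order $g$ for $b_0/a$. The coordinate $b_0$ in Theorem~\ref{Th:cone} says that the least slope of an effective divisor has order $(\log g)^{-2}$. We need this case as an ingredient and include its proof. Our subject, however, is the remaining coordinates and the cones of higher dimension.

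\subsubsection{Inequalities for families}
Moriwaki \cite{Moriwaki1} bounds $\omega^2_{\mathcal C/B}$ from below for all generically smooth families, and the inequalities of Zhang and Cinkir \cite{Zhang,Cinkir} involve the tropical curves $\Gamma_b$. In these results a node of type $i$ contributes on the order of $i$. Corollary~\ref{Cor:height} applies only to families that meet $U$, and for these it gives a contribution of order $(i\log(g/i))^2$.

\subsubsection{Siegel modular forms}
Both halves of our argument have models in the theory of abelian varieties. Tai \cite{Tai} produces modular forms with high vanishing by counting Fourier--Jacobi coefficients. Bounding the vanishing of a cusp form at a point where its norm is maximal goes back to Siegel; see \cite{PY}.

\subsubsection{Hyperbolic geometry}
We count coefficients using Mirzakhani's identification of Weil--Petersson volumes with intersection numbers \cite{Mir1}, and the estimates of \cite{Mir2,MZ}. The sum in Proposition~\ref{Prop:cuts} is of the kind she uses to bound Cheeger constants of random surfaces. Proposition~\ref{Prop:loops} imitates the deletion argument of Erd\H{o}s \cite{Erdos}.

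The discs in Section~\ref{Sec:grafting} are McMullen's complex earthquakes \cite{McMullen}; see also \cite{CZ}. Their role was suggested by the foliations by holomorphic discs in \cite{RWN}. Short separating curves and short systems of loops are studied in \cite{Sabourau,BPS}.

\section{Sections and their exponents}

\subsection{Boundary strata}

We use the following standard facts; see \cite{ACG,Cornalba}. On $\ocM_{h,n}$, the Arbarello--Cornalba class $\kappa$ is ample and the cotangent classes $\psi_j$ are nef. For a stable graph $G$ of genus $g$, put $\ocM_G=\prod_v\ocM_{h(v),n_v}$. The gluing map $\xi_G\colon\ocM_G\to\ocM_g$ is unramified. It pulls $\kappa$ back to the sum of the classes $\kappa$ of the factors, which we again call $\kappa$. Its conormal bundle is the direct sum of the line bundles $\psi_e$, where $\psi_e$ denotes the sum of the cotangent classes at the two halves of the edge $e$.

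\subsection{Exponents}\label{Sec:exponents}

Let $s$ be a section of weight $m$, and let $p$ be a point of $\ocM_G$. Choose coordinates $(q,y)$ on the deformation space of $\xi_G(p)$, where $q=(q_e)_{e\in E(G)}$ and $q_e$ is a smoothing parameter for the node $e$. After trivializing $\kappa$ we have an expansion
\[
s=\sum_{a\in\NN^{E(G)}}c_a(y)\,q^a .
\]
Let $A_G(s)\subset\NN^{E(G)}$ be the set of those $a$ that are coordinatewise at least some $a'$ with $c_{a'}\neq0$. We call its elements the \emph{exponents} of $s$ along $G$. The description of the skeleton in \cite[Section~5.2]{ACP} gives
\begin{equation}\label{Eq:trop}
\trop(s)(G,w)=\frac1m\min_{a\in A_G(s)}\sum_e w_ea_e .
\end{equation}

\begin{lemma}\label{Lem:exponents}
The set $A_G(s)$ is independent of the choices made, and is invariant under $\Aut(G)$. It has the following properties.
\begin{enumerate}
\item If $G\to G'$ is a contraction, then $A_{G'}(s)$ is the projection of $A_G(s)$.
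\item If $A_G(s)$ contains no $a'\leq a$ other than possibly $a$, then $c_a$ defines a global section of $m\kappa+\sum a_e\psi_e$ on $\ocM_G$, depending linearly on $s$.
\item If a family of stable curves over a disc has tropicalization $\Gamma$ at the origin, then the pullback of $s$ vanishes there to order at least $m\trop(s)(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $A_G(s)$ describes the smallest ideal generated by monomials in $q$ that contains the germ of $s$. So it does not depend on the coordinates or on the trivialization. It is locally constant in $p$ by the identity theorem, and $\ocM_G$ is connected. Invariance follows because $\Aut(G)$ acts on $\ocM_G$ over $\ocM_g$.

Property (1) is seen by regrouping the expansion. In (2), the germ of $s$ is congruent to $c_aq^a$ modulo the ideal generated by the $q_e^{a_e+1}$. This residue is intrinsic, and $q_e$ is a local generator of $\psi_e$. In (3), the pullback of $q_e$ vanishes to order $w_e$, and we apply \eqref{Eq:trop}.
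\end{proof}

\subsection{Cuts}

\begin{lemma}\label{Lem:bonds}
Let $x\in\RR^{E(G)}_{\geq0}$. If $\sum_{e\in\partial S}x_e\geq\phi(S)$ whenever $S$ and its complement both induce connected subgraphs, then the same inequality holds for all $S$.
\end{lemma}

\begin{proof}
Put $N=2g-2$. The function $j\mapsto\log\binom Nj$ on $\{0,\dots,N\}$ defines an even function on $\ZZ/N\ZZ$. It is subadditive: if $i+j\leq N$ then $\binom N{i+j}\leq\binom Ni\binom Nj$, and otherwise we apply this to $N-i$ and $N-j$.

Let $S_j$ be the connected components of $S$, and let $T_{jl}$ be the connected components of the complement of $S_j$. Each $T_{jl}$ has connected complement. Moreover $\partial S$ is the disjoint union of the sets $\partial T_{jl}$, and $\chi(S)\equiv-\sum\chi(T_{jl})$ modulo $N$. Hence $\phi(S)\leq\sum\phi(T_{jl})\leq\sum_{e\in\partial S}x_e$.
\end{proof}

\section{Grafting and the maximum principle}\label{Sec:grafting}

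Here we prove Theorem~\ref{Th:lengths}. The surface $X$ will be a point at which a natural norm of $s$ is maximal.

\subsection{Deligne metrics}

The line bundle $\kappa$ is the Deligne pairing $\langle\omega,\omega\rangle$ of the relative dualizing sheaf with itself. A conformal metric $\rho$ on a smooth curve $Y$ gives a hermitian metric on $\omega_Y$, with Chern form $c_\rho=-K_\rho\,dA_\rho/2\pi$. It therefore gives a norm $\|\cdot\|_\rho$ on the fiber of $\kappa$ at $Y$. We need three properties of this norm.
\begin{itemize}
\item[(D1)] If $\rho'=e^{2u}\rho$, then
\[
\log\|\cdot\|_{\rho'}=\log\|\cdot\|_\rho-\int_Yu\,(c_\rho+c_{\rho'}).
\]
\item[(D2)] For a smooth hermitian metric on $\omega$ in a family of smooth curves, the Chern form of $\kappa$ is the fiber integral of the square of the Chern form of $\omega$.
\item[(D3)] For a smooth hermitian metric on $\omega$ in a family of stable curves, the logarithm of the norm of a local generator of $\kappa$ is bounded near the singular fibers.
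\end{itemize}
For (D1) and (D2) see \cite[Section~6]{Deligne}. For algebraic families, (D3) follows from the continuity of the Deligne metric \cite{Moriwaki2}. An analytic family is locally pulled back from an algebraic one, and by (D1) a change of smooth metric alters the logarithm of the norm by a bounded amount.

We use (D1) to define $\|\cdot\|_\rho$ also for metrics of class $C^{1,1}$. Integration by parts shows that (D1) remains valid for such metrics. We write $\|\cdot\|_\hyp$ for the norm given by the hyperbolic metric. It is a smooth metric on $\kappa$ over $\cM_g$.

\begin{lemma}\label{Lem:area}
For every conformal metric $\rho$ of class $C^{1,1}$ on a smooth curve of genus $g\geq 2$,
\[
\log\|\cdot\|_\hyp\leq\log\|\cdot\|_\rho+\frac{\Area(\rho)}{2\pi}-(2g-2).
\]
\end{lemma}

\begin{proof}
Write the hyperbolic metric as $e^{2u}\rho$. Then $c_\hyp=e^{2u}dA_\rho/2\pi$ and $c_\hyp-c_\rho=\Delta u\,dA_\rho/2\pi$. So
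\[
-\int u\,(c_\rho+c_\hyp)
=\frac1{2\pi}\int\bigl(-2ue^{2u}-|\nabla u|^2\bigr)\,dA_\rho
\leq\frac1{2\pi}\int\bigl(1-e^{2u}\bigr)\,dA_\rho ,
\]
because $-te^t\leq1-e^t$ for all real $t$. The hyperbolic area is $2\pi(2g-2)$.
\end{proof}

\begin{lemma}\label{Lem:max}
If $s$ vanishes on the boundary, then $\|s\|_\hyp$ attains a maximum on $\cM_g$.
\end{lemma}

\begin{proof}
It is enough to show that $\|s\|_\hyp$ tends to zero at each boundary point. Near such a point, let $q_e$ be the smoothing parameters of all the nodes, and put $\Lambda=\sum\log|q_e|^{-1}$. Choose a smooth hermitian metric on $\omega$, and let $\rho$ be the corresponding metric on the smooth fibers. On a neck $xy=q_e$ it is comparable to $|dx/x|^2$, so $\Area(\rho)=O(\Lambda)$.

Let $m$ be the weight of $s$. After multiplying $\rho$ by a small constant, we may assume that $m\Area(\rho)/2\pi\leq\Lambda/2$. Since $\prod q_e$ divides $s$, property (D3) gives $\log\|s\|_\rho\leq-\Lambda+O(1)$. Lemma~\ref{Lem:area} now gives $\log\|s\|_\hyp\leq-\Lambda/2+O(1)$.
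\end{proof}

\subsection{The grafting family}

Let $X$ be a closed hyperbolic surface, and let $\gamma=\bigcup\gamma_e$ be a multicurve with dual graph $G$ and lengths $\ell_e$. For some $R>1$, the geodesics have disjoint collars with conformal coordinates $R^{-1}\leq|\zeta_e|\leq R$, in which $\gamma_e$ is the unit circle and the hyperbolic length element is
\[
\frac{\ell_e}{2\pi}\,\sec\Bigl(\frac{\ell_e}{2\pi}\log|\zeta_e|\Bigr)\frac{|d\zeta_e|}{|\zeta_e|}.
\]

Fix $1<r<R$. For $q$ in the polydisc $P=\{|q_e|<r^2\}$, remove from $X$ the annuli $r^{-1}\leq|\zeta_e|\leq r$, and glue in the necks
\[
\{(x_e,y_e)\ :\ x_ey_e=q_e,\ |x_e|<R,\ |y_e|<R\}.
\]
The gluing is given by $x_e=\zeta_e$ where $|x_e|>r$, and by $y_e=\zeta_e^{-1}$ where $|y_e|>r$. This produces a holomorphic family of stable curves $X_q$ over $P$. The fiber at $(1,\dots,1)$ is $X$, and the fiber at the origin has dual graph $G$.

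\begin{proposition}\label{Prop:frame}
There is a nowhere vanishing holomorphic section $\sigma$ of $\kappa$ over $P$ such that
\[
\|\sigma(q)\|_\hyp\leq\prod_e|q_e|^{-\ell_e^2/4\pi^2}
\]
whenever $0<|q_e|\leq1$ for all $e$. Equality holds if $|q_e|=1$ for all $e$.
\end{proposition}

\begin{proof}
Choose a smooth conformal metric on $X$ whose length element on the collars is $(\ell_e/2\pi)|d\zeta_e/\zeta_e|$. Extend it over the necks by $(\ell_e/2\pi)|dx_e/x_e|$, and call the result $\rho_q$. Since $dx_e/x_e$ generates $\omega$ on the neck, these metrics define a smooth hermitian metric on $\omega$ over the whole family.

Its Chern form vanishes on the necks and is pulled back from $X$ elsewhere, so its square is zero. By (D2) and (D3), the logarithm of the $\rho_q$-norm of a generator of $\kappa$ is pluriharmonic off the coordinate hyperplanes and locally bounded. It thus extends to a pluriharmonic function on $P$. Hence $\kappa$ has a generator $\sigma$ of constant $\rho_q$-norm.

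Now let $0<|q_e|\leq1$. Then $X_q$ is obtained by cutting $X$ along $\gamma$ and inserting the cylinders $|q_e|\leq|x_e|\leq1$. Let $\tau_q$ be the metric that equals the hyperbolic metric of $X$ on the cut surface and equals $\rho_q$ on the cylinders. It is of class $C^{1,1}$.

The metrics $\tau_q$ and $\rho_q$ differ only on the cut surface, where neither depends on $q$. By (D1), the $\tau_q$-norm of $\sigma$ is also constant, and we scale $\sigma$ to make it $1$. We have
\[
\frac{\Area(\tau_q)}{2\pi}-(2g-2)=\sum_e\frac{\ell_e^2}{4\pi^2}\log|q_e|^{-1},
\]
so the inequality follows from Lemma~\ref{Lem:area}. If all $|q_e|=1$, then $X_q$ is obtained from $X$ by twisting along $\gamma$, and $\tau_q$ is its hyperbolic metric.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:lengths}}

Let $s$ have weight $m$. Let $X$ be a point at which $\|s\|_\hyp$ is maximal, and scale $s$ so that the maximum is $1$. Fix a multicurve on $X$. By homogeneity and continuity, we may assume that the $w_e$ are positive integers. Put
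\[
T=\trop(s)(G,w),\qquad Q=\frac1{4\pi^2}\sum_ew_e\ell_e^2 .
\]

Restrict the grafting family to $q_e=z^{w_e}$, and write $s=f(z)\sigma^m$. The function $f$ is holomorphic near the closed unit disc. It vanishes at the origin to order at least $mT$, by Lemma~\ref{Lem:exponents}(3). On the unit circle $|f|=\|s\|_\hyp\leq1$. The Schwarz lemma gives $|f(z)|\leq|z|^{mT}$ on the disc.

By Proposition~\ref{Prop:frame}, the function $u(z)=\log\|s\|_\hyp$ therefore satisfies
\[
u(z)\leq m\,(T-Q)\log z\qquad\text{for }0<z\leq1,
\]
with equality at $z=1$. It follows that $u'(1)\geq m(T-Q)$. But $u$ is defined and smooth on a neighborhood of $1$, and has a maximum there. So $u'(1)=0$ and $T\leq Q$. \qed

\begin{example}
On $\ocM_2$ we have $5\kappa=\delta_0+7\delta_1$. The theorem gives a surface of genus $2$ whose nonseparating simple closed geodesics have length at least $2\pi\sqrt{1/5}=2.80\ldots$, and whose separating ones have length at least $2\pi\sqrt{7/5}=7.43\ldots$. For comparison, the corresponding minima on the Bolza surface are $3.05\ldots$ and $7.59\ldots$.
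\end{example}

\section{Sections with large tropicalization}\label{Sec:sections}

We construct the section $s_0$ by showing that the required vanishing imposes fewer linear conditions than there are sections.

\subsection{Weil--Petersson volumes}

Put
\[
V_{h,n}(\ell_1,\dots,\ell_n)=\int_{\ocM_{h,n}}\exp\Bigl(2\pi^2\kappa+\frac12\sum_j\ell_j^2\psi_j\Bigr),
\]
and write $V_{h,n}$ for the value at $\ell=0$ and $V_g$ for $V_{g,0}$. These are the Weil--Petersson volumes \cite{Mir1}. By \cite[Lemma~3.2]{Mir2},
\begin{equation}\label{Eq:lengths}
V_{h,n}(\ell_1,\dots,\ell_n)\leq e^{(\ell_1+\dots+\ell_n)/2}\,V_{h,n}
\end{equation}
for $\ell_j\geq 0$, and $V_{h-1,n+4}\leq V_{h,n+2}$. By \cite[Theorem~1.2]{MZ}, for fixed $n$ and $h\to\infty$ the volume $V_{h,n}$ is asymptotic to a positive constant times $(2h-3+n)!\,(4\pi^2)^{2h-3+n}/\sqrt h$.

Put $W(j)=(j-1)!\,(4\pi^2)^j/\sqrt j$. Using the second inequality to reduce to $n\leq3$, we find an absolute constant $K$ such that
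\begin{equation}\label{Eq:volumes}
V_{h,n}\leq K\,W(2h-2+n),\qquad V_g\geq K^{-1}\,W(2g-2)
\end{equation}
for all stable pairs $(h,n)$ and all $g\geq2$.

\subsection{Counting conditions}

Call a stable graph a \emph{rose} if it has one vertex, and a \emph{banana} if it has two vertices and no loops. In both cases its automorphisms induce all permutations of the edges. For an exponent $a$ of a section of weight $m$, we set
\[
\ell_e(a)=2\pi\sqrt{a_e/m}.
\]

\begin{lemma}\label{Lem:count}
Let $G$ be a rose or a banana of genus $g\geq3$ with $k\geq1$ edges. Let $\Omega\subset\RR^k_{\geq0}$ be a cube $\{\max\ell_e\leq L\}$ or a simplex $\{\sum\ell_e\leq L\}$. Let $Z_m\subset H^0(\ocM_g,m\kappa)$ be the subspace of elements having no exponent $a$ along $G$ with $\ell(a)\in\Omega$. Then
\[
\limsup_{m\to\infty}\frac{\codim Z_m}{h^0(\ocM_g,m\kappa)}
\leq\frac{2}{k!\,V_g}\int_\Omega\ \prod_vV_{h(v),n_v}(\ell)\ \prod_e\ell_e\,d\ell_e ,
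\]
where each half-edge is given the length of its edge.
\end{lemma}

\begin{proof}
We exclude the vectors $a$ with $\ell(a)\in\Omega$ in order of increasing total degree. By the invariance in Lemma~\ref{Lem:exponents}, we need only treat those with $a_1\leq\dots\leq a_k$. By part (2) of that lemma, each of them imposes at most $h^0(\ocM_G,\mathcal L)$ linear conditions, where $\mathcal L=m\kappa+\sum a_e\psi_e$.

Fixed multiples of $\kappa$ and of the $\psi_e$ descend to the coarse space of $\ocM_G$. The pushforward of $\mathcal L$ to the coarse space is therefore one of finitely many sheaves of rank at most one, tensored with a nef line bundle and with a power of an ample line bundle that grows with $m$. By Fujita's vanishing theorem \cite[Theorem~1.4.35]{Lazarsfeld}, it has no higher cohomology once $m$ is large, whatever $a$ is.

The generic stabilizer of $\ocM_G$ has order at most $2$. With $d=3g-3-k$, asymptotic Riemann--Roch gives
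\begin{align*}
h^0(\ocM_G,\mathcal L)&\leq\frac{2}{d!}\int_{\ocM_G}\mathcal L^d+O(m^{d-1})\\
&=2\Bigl(\frac m{2\pi^2}\Bigr)^d\prod_vV_{h(v),n_v}(\ell(a))+O(m^{d-1}),
\end{align*}
uniformly for $\ell(a)\in\Omega$. In the same way, $h^0(\ocM_g,m\kappa)$ is asymptotic to $(m/2\pi^2)^{3g-3}V_g$. Since $da_e=(m/2\pi^2)\,\ell_e\,d\ell_e$, the sum over $a$ is a Riemann sum for the stated integral.
\end{proof}

\subsection{Separating sets of nodes}

\begin{proposition}\label{Prop:cuts}
Let $g$ be sufficiently large. For all large $m$ there is a section $s_1$ of weight $m$ such that
\[
\sum_{e\in\partial S}\ell_e(a)\geq\frac14\,\phi(S)
\]
for every stable graph $G$, every $a\in A_G(s_1)$, and every $S\subset V(G)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:bonds} we may assume that $S$ and its complement are nonempty and connected. Contracting all edges outside $\partial S$ then gives a banana, and does not change $\chi(S)$. By Lemma~\ref{Lem:exponents}(1), it suffices to treat bananas.

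Put $N=2g-2$. A banana is determined by its number of edges $k$ and by the smaller value $j$ of $\chi$ on its two vertices. We apply Lemma~\ref{Lem:count} to the simplex with $L=\frac14\log\binom Nj$. Note that
\[
\frac{W(j)\,W(N-j)}{W(N)}=\binom Nj^{-1}\Bigl(\frac N{j(N-j)}\Bigr)^{3/2}\leq3\binom Nj^{-1}.
\]
By \eqref{Eq:lengths} and \eqref{Eq:volumes}, the bound in that lemma is at most
\[
6K^3\binom Nj^{-1}e^L\,\frac{L^{2k}}{(2k)!}.
\]
The sum over $k$ is at most $6K^3\binom Nj^{-1/2}$, and the sum of these over $1\leq j\leq N/2$ is $O(g^{-1/2})$. For large $g$ this is less than $1$. So the finitely many subspaces $Z_m$ have nonzero intersection when $m$ is large.
\end{proof}

\subsection{Nonseparating nodes}

Along $\Delta_0$, a direct count gives only a bounded order of vanishing. We count instead in a slightly larger genus, and then remove the extra handles.

\begin{proposition}\label{Prop:loops}
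For sufficiently large $g$, the class $\kappa-\dfrac{(\log g)^2}{72\pi^2}\,\delta_0$ is big on $\ocM_g$.
\end{proposition}

\begin{proof}
Put $r=\lceil\sqrt g\,\rceil$, $L=\frac13\log g$ and $t=L^2/4\pi^2$. Apply Lemma~\ref{Lem:count} in genus $g+r$, to the rose with $r$ loops and the cube of side $L$. By \eqref{Eq:lengths} and \eqref{Eq:volumes}, the bound is at most $2K^2(Le^L)^r/r!$, which tends to zero. So there is a section $s$ on $\ocM_{g+r}$, of some weight $m$, such that each of its exponents along this rose has an entry larger than $tm$.

We define nonzero sections $s^{(j)}$ of line bundles on $\ocM_{g+r-j,2j}$, for $0\leq j\leq r$, starting from $s^{(0)}=s$. Let $a_{j+1}$ be the order of vanishing of $s^{(j)}$ along the divisor $\Delta_0$ of curves with a nonseparating node. For $j<r$, let $s^{(j+1)}$ be the leading coefficient of $s^{(j)}$ along the gluing map onto $\Delta_0$.

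Near a curve with two nonseparating nodes, $s^{(j)}$ is divisible by the $a_{j+1}$-th power of each of the two smoothing parameters. Hence
\[
a_1\leq a_2\leq\dots\leq a_{r+1}.
\]
The vector $(a_1,\dots,a_r)$ is the lexicographically least exponent of $s$ along the rose, so $a_r>tm$.

Now $s^{(r)}$ is a section of $m\kappa+\sum_{e=1}^ra_e\psi_e$ on $\ocM_{g,2r}$ that vanishes to order $a_{r+1}$ on $\Delta_0$. Dividing by $a_{r+1}$ and adding nef classes, we see that
\begin{equation}\label{Eq:class}
u\,\kappa+\psi_1+\dots+\psi_n-\delta_0
\end{equation}
is pseudoeffective on $\ocM_{g,n}$ for $n=2r$ and $u=1/t$. Here $\psi_1,\dots,\psi_n$ are the cotangent classes of the individual marked points.

It remains to forget these points. Let $p\colon\ocM_{g,n+1}\to\ocM_{g,n}$ be the forgetful map. Since $\psi_{n+1}$ is nef, the operation
\[
D\longmapsto\frac{p_*(D\cdot\psi_{n+1})}{2g-2+n}
\]
preserves pseudoeffectivity. We have $\kappa=p^*\kappa+\psi_{n+1}$ and $\delta_0=p^*\delta_0$, and $\psi_j\psi_{n+1}=p^*\psi_j\cdot\psi_{n+1}$ for $j\leq n$. Also $p_*\psi_{n+1}=2g-2+n$ and $p_*\psi_{n+1}^2=\kappa$. So the operation takes a class of the form \eqref{Eq:class} to another class of that form, and multiplies $u+1$ by $(2g-1+n)/(2g-2+n)$.

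After $2r$ steps, we find that $u\kappa-\delta_0$ is pseudoeffective on $\ocM_g$, where
\[
u=\Bigl(1+\frac1t\Bigr)\Bigl(1+\frac r{g-1}\Bigr)-1 .
\]
For large $g$ we have $u<2/t$. Since $\kappa$ is ample, $\kappa-(t/2)\delta_0$ is big.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:main}(1)}

Let $m$ be large and divisible. Take $s_1$ as in Proposition~\ref{Prop:cuts}. By Proposition~\ref{Prop:loops}, there is a section $s_2$ of the same weight whose exponents satisfy $\ell_e\geq\frac15\log g$ at every nonseparating edge of every graph. At a separating edge, the exponents of $s_1$ satisfy $\ell_e\geq\frac14\log(2g-2)$.

Put $s_0=s_1s_2$, which has weight $2m$. Every exponent $a$ of $s_0$ is an exponent of both $s_1$ and $s_2$. So the vector with entries $x_e=10\pi\sqrt{a_e/m}$ is admissible, and
\[
\frac1{2m}\sum_ew_ea_e=\frac1{200\pi^2}\sum_ew_ex_e^2\geq\frac{\cE(G,w)}{200\pi^2}.
\]
The claim follows from \eqref{Eq:trop}. \qed

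\section{Short multicurves of prescribed type}\label{Sec:multicurves}

In this section, $X$ is a closed hyperbolic surface of genus $g$ with systole at least $10$. We prove that every admissible vector bounds the lengths of some multicurve on $X$.

\subsection{A ribbon graph on $X$}

Choose a maximal $1$-separated subset of $X$, and subdivide its Delaunay polygons into geodesic triangles. Each triangle has sides of length at least $1$ and is inscribed in a circle of radius at most $1$. Its area is therefore bounded below by an absolute constant. Let $\cD$ be the dual graph of the triangulation. It is trivalent, it has $O(g)$ vertices, and it can be drawn on $X$ with edges of length at most $4$.

For a connected subgraph $H\subset\cD$, let $N(H)\subset X$ be its ribbon neighborhood. We write $\genus(H)$ for the genus of $N(H)$, which is half the rank of the intersection form on $H_1(H)$. Thus $\genus(\cD)=g$.

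We will use the following fact twice. Given a spanning tree in a ribbon graph of genus at least $i$, there are $2i$ further edges which, together with the tree, form a ribbon graph of genus $i$ with one boundary circle. Indeed, a skew-symmetric matrix of rank at least $2i$ has a nonsingular principal submatrix of size $2i$, and we apply this to the intersection matrix of the fundamental cycles.

Put $\theta(i)=i\log(6g/i)$. This function is increasing and concave on $(0,2g]$.

\begin{lemma}\label{Lem:growth}
For every vertex $o$ of $\cD$ and every $1\leq i\leq g$, there is a connected subgraph of $\cD$ that contains $o$, has genus at least $i$, and has $O(\theta(i))$ edges.
\end{lemma}

\begin{proof}
Let $B$ be a set of vertices inducing a connected subgraph $H$, and let $p$ be the number of edges leaving $B$. Glue the triangles of $B$ along the sides dual to the edges of $H$. This gives a hyperbolic surface of the same genus as $H$, with piecewise geodesic boundary. It has $p$ corners and at most $p$ boundary circles. By the Gauss--Bonnet formula, its area is at most $4\pi\genus(H)+3\pi p$. Hence
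\begin{equation}\label{Eq:iso}
|B|\leq A\,\bigl(\genus(H)+p\bigr)
\end{equation}
for an absolute constant $A$, which we take to be an integer.

If $\cD$ has fewer than $2Ai$ vertices, we take all of $\cD$. Otherwise choose a connected set $B_0$ of $2Ai$ vertices containing $o$, and let $B_j$ be its neighborhood of radius $j$. As long as the subgraph induced by $B_j$ has genus less than $i$, inequality \eqref{Eq:iso} gives $p\geq|B_j|/2A$, and so
\[
|B_{j+1}|\geq\Bigl(1+\frac1{6A}\Bigr)|B_j| .
\]
The genus therefore reaches $i$ for some $j=O(\log(6g/i))$.

Extend a spanning tree of $B_0$ to a spanning tree of $B_j$ in which every vertex is within distance $j$ of $B_0$. Choose $2i$ further edges as above. The required subgraph consists of these edges, the paths in the tree from their endpoints to $B_0$, and the spanning tree of $B_0$.
\end{proof}

\subsection{Cutting along curves}\label{Sec:cutting}

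Draw one cross-cut through each band of $N(H)$. These cross-cuts divide $N(H)$ into discs. Consider a system of disjoint simple closed curves in the interior of $N(H)$, each essential in $X$. We say that it has \emph{multiplicity} at most $M$ if it meets each cross-cut transversally in at most $M$ points. Each of its curves is then homotopic to a curve of length at most $4M|E(H)|$.

\begin{lemma}\label{Lem:cut}
Let $Y$ be a component of $N(H)$ cut along a system of multiplicity at most $M$.
\begin{enumerate}
\item If $Y$ has positive genus, then it contains a nonseparating simple closed curve meeting each cross-cut at most $M+1$ times.
\item Suppose $Y$ has genus at least $h$, and let $\Pi$ be a set of boundary circles of $Y$. Then $Y$ contains a simple closed curve, meeting each cross-cut at most $4(M+1)$ times, which together with $\Pi$ bounds a connected subsurface of genus $h$. The complement of this subsurface in $Y$ is connected.
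\end{enumerate}
\end{lemma}

\begin{proof}
The system divides each cross-cut into at most $M+1$ segments, and these segments divide $Y$ into discs. So $Y$ is the ribbon neighborhood of a graph $H_Y$ that has one vertex in each disc and crosses each segment of $Y$ once.

For (1), take a fundamental cycle of $H_Y$ that has nonzero intersection number with another cycle.

For (2), take a spanning tree of $H_Y$ together with $2h$ further edges, forming a ribbon graph of genus $h$ with one boundary circle. Join each circle of $\Pi$ to this graph by an arc inside one of the discs. A regular neighborhood of the union of the graph, the arcs and $\Pi$ has genus $h$, and has exactly one boundary circle besides those in $\Pi$. This circle crosses each segment at most twice next to $H_Y$, and at most once near each end. Its other side is connected because $Y$ is connected.
\end{proof}

\subsection{Realizing a stable graph}

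\begin{proposition}\label{Prop:multicurve}
Let $G$ be a stable graph of genus $g$ with $k\geq1$ edges, and let $x$ be admissible. Then $X$ has a multicurve with dual graph $G$ such that
\[
\ell_X(\gamma_e)\leq C'_k\,x_e\quad\text{for all } e,
\]
where $C'_k$ depends only on $k$.
\end{proposition}

\begin{proof}
All implied constants in this proof depend only on $k$. Let $T$ be a spanning tree of $G$ that maximizes $\sum_{e\in T}x_e$. Root it at a vertex for which $\chi$ is largest. For any other vertex $v$, let $e_v$ be the edge of $T$ leading from $v$ towards the root, and let $S_v$ consist of $v$ and its descendants. Put $\chi_v=\chi(S_v)$.

By the choice of $T$, the edge $e_v$ has the largest value of $x$ in $\partial S_v$. Hence
\[
k\,x_{e_v}\geq\phi(S_v)\geq\chi_v\log\frac{2g-2}{\chi_v}.
\]
By the choice of the root, $\chi_v\leq\frac k{k+1}(2g-2)$. It follows that
\begin{equation}\label{Eq:budget}
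\theta(\chi_v)=O(x_{e_v}).
\end{equation}

We construct the curves one at a time, inside $N(H)$ for a growing connected subgraph $H$ that contains a fixed vertex $o$. At each stage, one component $Y$ of the cut surface contains all of $\partial N(H)$, and the next curve is chosen in $Y$. When $H$ is enlarged, $Y$ remains connected, and its genus increases by the same amount as that of $H$.

We begin with the $b=b_1(G)\leq k$ edges outside $T$. By Lemma~\ref{Lem:growth}, we can take $H$ of genus at least $b$ with $O(\log g)$ edges. Apply Lemma~\ref{Lem:cut}(1) a total of $b$ times. Assign the resulting curves to the edges outside $T$, and label the two sides of each curve by the two halves of its edge.

Next we treat the vertices other than the root, in order of increasing $\chi_v$, so that each comes after its descendants. When we reach $v$, let $i_v$ be the sum of $b$ and the weights of the vertices treated so far, including $v$. Then $i_v\leq g$. Each of these weights is at most $\chi_v$, so also $i_v\leq2k\chi_v$. If $i_v>0$, enlarge $H$ by the subgraph that Lemma~\ref{Lem:growth} provides for $o$ and $i_v$. Now $H$ has $O(\theta(\chi_v))$ edges in all, and $Y$ has genus at least $h(v)$.

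Apply Lemma~\ref{Lem:cut}(2) with $h=h(v)$, taking for $\Pi$ the boundary circles labeled by half-edges at $v$. All half-edges at $v$ occur here, except the one belonging to $e_v$. Assign the new curve to $e_v$ and the subsurface it cuts off to $v$. Replace $Y$ by the complementary part, and label its new boundary circle by the other half of $e_v$.

At each stage, the dual graph of the system in $X$ is the contraction of $G$ along the edges not yet assigned. This graph is stable, so the curves are essential and pairwise nonisotopic. At the end the dual graph is $G$.

Each step multiplies $M+1$ by at most $5$, so the multiplicity stays below $5^k$. The curves assigned to edges outside $T$ are thus homotopic to curves of length $O(\log g)$, which is $O(x_e)$. The curve assigned to $e_v$ is homotopic to one of length $O(\theta(\chi_v))$, which is $O(x_{e_v})$ by \eqref{Eq:budget}. The geodesic representatives form the required multicurve.
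\end{proof}

\section{The effective cone of $\ocM_g$}\label{Sec:proofs}

\subsection{Proof of Theorem~\ref{Th:main}(2)}

Let $s$ be any section. Replace $s$ and $s_0$ by powers of equal weight, and let $s'$ be their product. Then
\[
\trop(s')=\tfrac12\trop(s)+\tfrac12\trop(s_0),
\]
and both terms are nonnegative. The section $s'$ vanishes on the boundary. Let $X$ be the surface that Theorem~\ref{Th:lengths} associates to $s'$.

Applying that theorem to a single simple closed geodesic, of length $\ell$, gives
\[
\frac{\ell^2}{4\pi^2}\geq\frac{(\log g)^2}{400\pi^2}.
\]
So the systole of $X$ is at least $\frac1{10}\log g$, which exceeds $10$ for large $g$.

Given $\Gamma=(G,w)$, let $x$ be an admissible vector at which the minimum defining $\cE(\Gamma)$ is attained. Apply Theorem~\ref{Th:lengths} to the multicurve of Proposition~\ref{Prop:multicurve}. We get
\[
\trop(s)(\Gamma)\leq2\trop(s')(\Gamma)\leq\frac{(C'_k)^2}{2\pi^2}\,\cE(\Gamma),
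\]
which completes the proof. \qed

\subsection{Proof of Theorem~\ref{Th:cone}}

The value of $\trop(s)$ at a tropical curve with one edge, of length one, is the order of $s$ along the corresponding boundary divisor, divided by the weight. So Theorem~\ref{Th:main}(1) shows that $\kappa-\sum\beta_i\delta_i/200\pi^2$ is effective. Since $\kappa$ is ample and $12\lambda=\kappa+\delta$, the class
\[
\lambda-\frac1{4800\pi^2}\sum_i\beta_i\delta_i
\]
is big. This proves (1). It also shows that $\kappa-\delta$ is $\QQ$-effective for large $g$.

For (2), we may assume by continuity that $D$ is an effective $\QQ$-divisor. Removing its boundary components only increases the $b_i$, so we may assume that it has none. We claim that all $b_i$ are then nonnegative.

We use the test curves of \cite{HMu}, which cover the boundary divisors and so meet $D$ nonnegatively. For $i\geq1$, attach a general pointed curve of genus $i$ to a moving point on a general curve of genus $g-i$. This gives $(2g-2i-2)b_i\geq0$. Gluing a fixed general point to a moving point on a general curve of genus $g-1$ gives $(2g-2)b_0\geq b_1$. This proves the claim.

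The class
\[
D+\frac a{12}(\kappa-\delta)=\frac a6\,\kappa-\sum_ib_i\delta_i
\]
is $\QQ$-effective. As all $b_i\geq0$, there is a section of some weight $m$ that vanishes along each $\Delta_i$ to order at least $6mb_i/a$. Theorem~\ref{Th:main}(2) gives $6b_i/a\leq C_1\beta_i$. \qed

\subsection{Proof of Corollary~\ref{Cor:height}}

Let $U\subset\cM_g$ be the locus where $s_0$ does not vanish, and let $m$ be the weight of $s_0$. The pullback of $s_0$ to $B$ is a nonzero section of a line bundle of degree $m\,\omega^2_{\mathcal C/B}$. By Lemma~\ref{Lem:exponents}(3), it vanishes at $b$ to order at least $m\trop(s_0)(\Gamma_b)$. Summing over $b$ and applying Theorem~\ref{Th:main}(1) gives the result. \qed

\subsection{Cones of large dimension}

\begin{remark}\label{Rem:maximal}
The constant $C_k$ in Theorem~\ref{Th:main} cannot be taken independent of $k$. Let $G$ be trivalent with all weights zero, and let all $w_e=1$. Then $\val_\Gamma$ is the order of vanishing at a point of $\ocM_g$. Counting Taylor coefficients gives
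\[
\sup_s\,\trop(s)(\Gamma)\geq\Bigl(\int_{\ocM_g}\kappa^{3g-3}\Bigr)^{1/(3g-3)},
\]
and the right side has order $g^{5/3}$ by \eqref{Eq:volumes}. On the other hand, if $G$ runs through a family of expanders, then a constant vector of size $O(\log g)$ is admissible, and so $\cE(\Gamma)=O(g(\log g)^2)$.

Through Theorem~\ref{Th:lengths}, the exponent $5/3$ corresponds to pants decompositions whose curves have length about $g^{1/3}$. The problem of finding the true order on the maximal cones of $M_g^{\trop}$ is in this way tied to the lengths of pants decompositions of random surfaces, studied in \cite{GPY}.
\end{remark}

\end{document}
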